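# Approximating Kostka numbers in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized algorithm that approximates the number of semistandard Young tableaux of any straight or skew shape and any content. It achieves relative error $\varepsilon$ in time polynomial in $1/\varepsilon$ and the number of cells, and it also samples such tableaux. The best previous guarantee for general Kostka numbers was an exponential factor. The theorem allows bounds on the entries, and weights that include Barvinok's weighted contingency tables. The proof is elementary and self-contained.

## 1. Introduction

Let $\theta=\Lambda/\kappa$ be a skew Young diagram with $N$ cells, and let $\mu=(\mu_1,\dots,\mu_m)$ be positive integers with sum $N$. A semistandard tableau of shape $\theta$ and content $\mu$ fills $\theta$ with $\mu_j$ copies of each letter $j$, weakly increasing along rows and strictly increasing down columns. The number of such tableaux is the Kostka number $K_{\theta,\mu}$. For $\kappa=\emptyset$ these numbers are the weight multiplicities of the irreducible polynomial representations of $GL_m$. When no two rows of $\theta$ share a column, they count contingency tables.

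### Previous results

Barvinok [B] approximated the total weight $T(R,C;W)$ of contingency tables within an exponential factor, in time polynomial in the sum $N$ of the entries. Relative error $\varepsilon$ was long known only in special cases, such as the permanent [JSV] and large margins [DKM]. It now follows from the algorithm of Chen and Liu for common bases of two matroids [CL, Corollary C.21].

Kostka numbers are not known to reduce to matroid or polymatroid intersection. Their natural polytopes, the Gelfand–Tsetlin polytopes, can have non-integral vertices [DM]. Exact computation is #P-hard for binary input [N1]. Volume methods give approximations when the parameters are large and deep inside the feasible cone [N2].

For arbitrary straight shapes, the best guarantee I know is due to Leake and Zhang [LZ]. Their deterministic algorithm runs in time polynomial in $N$ and approximates within a factor $(e(m+N)/m)^m$.

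### The new result

Call $W:\theta\times[m]\to\mathbb Q_{>0}$ *monotone* if, for each $j<m$, the ratio $W(b,j+1)/W(b,j)$ weakly increases along the rows and down the columns of $\theta$. Put
$$K(\theta,\mu;W)=\sum_T\prod_{b\in\theta}W(b,T(b)),$$
where $T$ runs over the semistandard tableaux of shape $\theta$ and content $\mu$.

**Theorem 1.** There is a randomized algorithm that, given $\theta$, $\mu$, a monotone $W$ and $0<\varepsilon<1$, computes $K=K(\theta,\mu;W)$ within relative error $\varepsilon$ with probability at least $3/4$. If $K>0$, it also samples a tableau with probability proportional to its weight, up to total variation error $\varepsilon$. Its running time is polynomial in $N$, $1/\varepsilon$ and the bit length of $W$.

**Corollary 2.** The same counting guarantee holds for:

1. all Kostka numbers and skew Kostka numbers;
2. the number of tableaux of given skew shape and content with arbitrary bounds $A(b)\le T(b)\le B(b)$, and hence all coefficients of flagged skew Schur polynomials;
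3. the quantity $T(R,C;W)$ of [B] with positive weights.

Items 1 and 2 are new. Item 3 recovers the known case.

*Proof.* For item 1 take $W=1$.

For item 2, replace $A(b)$ by the maximum of $A$ weakly northwest of $b$, and $B(b)$ by the minimum of $B$ weakly southeast of $b$. This does not change the count. The weight $W(b,j)=q^{(A(b)-j)_++(j-B(b))_+}$ is then monotone. For $q=\varepsilon/(4N^N)$, the tableaux violating a bound contribute at most $\varepsilon/4$. Run the algorithm with accuracy $\varepsilon/4$, and replace an output below $1/2$ by $0$.

For item 3, take rows of lengths $r_i$ sharing no column, $\mu=C$, and $W(b,j)=w_{ij}$ for $b$ in row $i$. ∎

As in [B] and [LZ], the running time is polynomial in $N$, not in $\log N$. I do not treat binary-encoded shapes or general Littlewood–Richardson coefficients, and I have not optimized the exponents.

### Method and credit

We run a Markov chain that deletes one letter by Schützenberger's jeu de taquin and inserts another. The annealing and the learned weights follow the scheme of [JSV]. The main step is Theorem 5, which constructs flows of small energy for this chain.

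The energy is controlled by quadratic forms with at most one positive eigenvalue. For the content variables of unweighted tableaux, this signature is part of the Lorentzian property of Schur and skew Schur polynomials [HMMS, Z]. We need it jointly in the shape and the content, for weighted and partly filled tableaux, and we prove it directly.

The idea of building a flow along a decision tree and charging its energy to such a form is one I recall from a 2026 OpenAI preprint on common bases of matroids, which I cite from memory. A continuous relative appears in [BBN]. No result of these works is used below.

## 2. A relaxed model

We may assume that $N\ge2$ and that $\theta$ has no empty rows or columns. If it has $k$ rows, then $k,m,\Lambda_1\le N$.

Extend every row infinitely to the left. A *cell* is now a pair $(i,c)$ with $i\in[k]$, $c\in\mathbb Z$ and $c\le\Lambda_i$. A *shape* is a weakly decreasing $\lambda\in\mathbb Z^k$ with $\lambda\le\Lambda$. We set $\lambda_{k+1}=-\infty$. If $\lambda_i>\lambda_{i+1}$, then $i$ is a *corner row* and $(i,\lambda_i)$ is a *corner*. Write $\alpha\prec\lambda$ if $\lambda_{i+1}\le\alpha_i\le\lambda_i$ for all $i$.

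From now on a *tableau* is a chain $\lambda^0\prec\dots\prec\lambda^m=\Lambda$, with the letter $j$ in the cells of $\lambda^j/\lambda^{j-1}$. **The inner shape $\lambda^0$ is free.** The set $\Omega(\nu)$ of tableaux of content $\nu\in\mathbb N^m$ is finite. It is nonempty, since all letters can go in row $k$.

Let $u_0,\dots,u_{m-1}$ be positive functions on cells, and put
$$w_j(\lambda)=\prod_{b\in\Lambda/\lambda}u_j(b),\qquad \operatorname{wt}(T)=\prod_{j=0}^{m-1}w_j(\lambda^j),\qquad Z(\nu)=\sum_{T\in\Omega(\nu)}\operatorname{wt}(T).$$
Thus a cell $b$ with letter $j$ contributes $u_0(b)\cdots u_{j-1}(b)$.

Fix $\eta=1/(4N^3)$. The weights are *admissible* if, whenever $b'$ is the left neighbour $b^\leftarrow$ or the upper neighbour $b^\uparrow$ of $b$,
$$u_0(b)\ge4u_0(b'),\qquad u_j(b)\ge(1+\eta)u_j(b')\quad(j\ge1).$$
They are *weakly admissible* if this holds with $2$ and $1$ in place of $4$ and $1+\eta$. Multiplying one value of an admissible system by $1+\eta$ leaves it weakly admissible.

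### Slides

Let $v=(\lambda^l)$ be a tableau and $i_0$ a corner row of $\lambda^0$. Define $i_1,\dots,i_m$ as follows. If $\lambda^{l-1}_{i_{l-1}}=\lambda^l_{i_{l-1}+1}$, step $l$ *drops* and $i_l=i_{l-1}+1$. Otherwise step $l$ is *level* and $i_l=i_{l-1}$. This is the usual jeu de taquin path.

The interlacing inequalities show that $i_l$ is a corner row of $\lambda^l$ and that $\lambda^{l-1}-e_{i_{l-1}}\prec\lambda^l-e_{i_l}$. If step $p$ is level, then
$$T=(\lambda^0-e_{i_0},\dots,\lambda^{p-1}-e_{i_{p-1}},\lambda^p,\dots,\lambda^m)$$
is a tableau with one more $p$ than $v$. We call $(v,T)$ an *edge* with letter $p$ and row $i_{p-1}$.

Conversely, a tableau $T=(\alpha^l)$ and a row $i$ containing $p$ determine exactly one such edge. Indeed, we must have $i_{p-1}=i$. We must then have $i_{l-1}=i_l-1$ if $i_l\ge2$ and $\alpha^{l-1}_{i_l-1}=\alpha^l_{i_l}$, and $i_{l-1}=i_l$ otherwise. These choices give a tableau $v$, which we denote by $\operatorname{del}(T,p,i)$.

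## 3. A decision tree and its quadratic forms

In this section the weights are weakly admissible. We reveal a tableau from the largest letter down. Each letter is revealed from the top row down, and each row from right to left.

### States

A *state* is a tuple $\sigma=(j,r,\lambda,\beta,\omega)$. It consists of an active letter $j$, an active row $r$, a shape $\lambda$, a remaining content $\beta\in\mathbb N^j$ and a number $\omega>0$.

A *completion* of $\sigma$ is a chain $\lambda^0\prec\dots\prec\lambda^{j-1}\prec\lambda$ of content $\beta$ whose letters $j$ lie in rows $\ge r$. Its weight is $\omega\prod_{l<j}w_l(\lambda^l)$. Every state has a completion. We write $\sigma\pm e_p$ for the result of replacing $\beta$ by $\beta\pm e_p$.

For a shape $\alpha$, let $F_{j-1}(\alpha;\beta)$ be the sum of $\prod_{l<j}w_l(\lambda^l)$ over chains $\lambda^0\prec\dots\prec\lambda^{j-1}=\alpha$ of content $(\beta_1,\dots,\beta_{j-1})$. Extend $F_{j-1}$ to all integer vectors $\alpha\le\Lambda$ so that it is *alternating* in the numbers $\alpha_i-i$.

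Define a linear functional on $\mathbb R[x_1,\dots,x_k,y_1,\dots,y_j]$ by
$$\langle x^ay^\gamma\rangle_\sigma=\omega\sum_zF_{j-1}(\lambda-a-z;\beta+\gamma),\tag{1}$$
where $z\in\mathbb N^k$ is supported on rows $\ge r$ and $|z|=\beta_j+\gamma_j$. Informally, $x_i$ removes a cell from row $i$, and $y_p$ asks for one more letter $p$. We also use (1) when $\lambda$ is not a shape or $\beta_j<0$; an empty sum is $0$.

If $i\ge r$, $\lambda_i=\lambda_{i+1}$, and $f$ is symmetric in $x_i,x_{i+1}$, then
$$\langle x_if\rangle_\sigma=0.\tag{2}$$
This holds because exchanging coordinates $i$ and $i+1$ of $a+z$ negates $F_{j-1}(\lambda-e_i-a-z)$.

For $r<k$ put
$$\sigma'=(j,r,\lambda-e_r,\beta-e_j,\omega),\qquad\sigma''=(j,r+1,\lambda,\beta,\omega).$$
Split (1) according to whether $z_r\ge1$, and note that $\langle y_jf\rangle_{\sigma'}=\langle x_rf\rangle_\sigma$. This gives
$$\langle f\rangle_\sigma=\langle f\rangle_{\sigma'}+\langle f\rangle_{\sigma''},\qquad\langle(y_j-x_r)f\rangle_{\sigma'}=\langle x_rf\rangle_{\sigma''}.\tag{3}$$

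For a linear form $\xi$, write $\xi[x_i]$ and $\xi[y_p]$ for its coefficients. Given $\tau\in\mathbb R$, put
$$\xi'=\xi+\tau(y_j-x_r),\qquad\xi''=\xi-\tau x_r.$$
Expanding and using (3), we obtain
$$\langle\xi'\rangle_{\sigma'}+\langle\xi''\rangle_{\sigma''}=\langle\xi\rangle_\sigma,\qquad
\langle\xi'^2\rangle_{\sigma'}+\langle\xi''^2\rangle_{\sigma''}=\langle\xi^2\rangle_\sigma+\tau^2\langle x_ry_j\rangle_{\sigma''}.\tag{4}$$

### The tree

There are three kinds of states.

* **Branch:** $r<k$, $\beta_j\ge1$ and $\lambda_r>\lambda_{r+1}$. The first child is $\sigma'$ and the second is $\sigma''$.
* **Skip:** $r<k$, $\beta_j\ge1$ and $\lambda_r=\lambda_{r+1}$. The only child is $\sigma''$.
* **End:** $r=k$ or $\beta_j=0$. Here $\lambda^{j-1}$ must equal $\alpha=\lambda-\beta_je_k$. If $j=1$, the state is a leaf. Otherwise its child is $\sigma^\dagger=(j-1,1,\alpha,(\beta_1,\dots,\beta_{j-1}),\omega w_{j-1}(\alpha))$.

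The completions of a state correspond bijectively to the leaves below it. Moreover,
$$\langle1\rangle_\sigma\text{ is the total weight of the completions of }\sigma.\tag{5}$$
This is immediate at an end state, and follows by induction from (2) and (3) at the other states.

Suppose $r$ is a corner row. Then $\langle x_r\rangle_\sigma$ is the weight of those completions of $\sigma+e_j$ that put a $j$ in row $r$. Also $\langle x_r^2\rangle_\sigma\ge0$, by (5) if $\lambda_r-\lambda_{r+1}\ge2$ and by (2) otherwise. If moreover $r<k$, then $\langle x_r\rangle_{\sigma''}$ and $\langle x_ry_j\rangle_{\sigma''}$ are positive.

At an end state, let $\bar\xi$ be obtained from $\xi$ by substituting $x_r+\dots+x_k$ for $y_j$. For a corner $b$ of $\alpha$ in row $i$, write $x_b=x_i$. Define $\xi^\dagger$ by keeping the coefficients of $y_1,\dots,y_{j-1}$ and setting
$$\xi^\dagger[x_i]=u_{j-1}(b)\,\bar\xi[x_b],\quad\text{where $b$ is the corner of $\alpha$ in column }\alpha_i.$$

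**Lemma 3.**

(a) Suppose $r<k$ and $\lambda_r=\lambda_{r+1}$, and take $\tau=\xi[x_r]-\xi[x_{r+1}]$. Then $\langle\xi''\rangle_{\sigma''}=\langle\xi\rangle_\sigma$ and $\langle\xi''^2\rangle_{\sigma''}\ge\langle\xi^2\rangle_\sigma$.

(b) At an end state with $j\ge2$, we have $\langle\xi^\dagger\rangle_{\sigma^\dagger}=\langle\xi\rangle_\sigma$ and
$$\langle(\xi^\dagger)^2\rangle_{\sigma^\dagger}-\langle\xi^2\rangle_\sigma\ \ge\ \sum_b\Big(1-\frac{u_{j-1}(b^\leftarrow)}{u_{j-1}(b)}\Big)\xi^\dagger[x_b]^2\langle x_b^2\rangle_{\sigma^\dagger}\ \ge\ 0,$$
where $b$ runs over the corners of $\alpha$.

(c) At a leaf, put $\ell(\xi)=\sum_bu_0(b)\bar\xi[x_b]$. Then $\langle\xi\rangle_\sigma=\omega w_0(\alpha)\ell(\xi)$ and $\langle\xi^2\rangle_\sigma\le\omega w_0(\alpha)\ell(\xi)^2$.

*Proof.* (a) The form $\xi'$ is symmetric in $x_r,x_{r+1}$, and $\langle f\rangle_{\sigma'}=\langle x_rf\rangle_{\sigma-e_j}$. So both $\sigma'$ terms in (4) vanish by (2). By (2) and (3),
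$$\langle x_ry_j\rangle_{\sigma''}=-\langle x_r^2\rangle_\sigma=\langle x_rx_{r+1}\rangle_\sigma.$$
This is positive by (5) if $\lambda-e_r-e_{r+1}$ is a shape, and zero by (2) otherwise.

(b), (c) Write $F=F_{j-1}$, suppressing unchanged content. On monomials free of $y_j$, the functional is $x^ay^\gamma\mapsto\omega F(\alpha-a;\beta+\gamma)$. By alternation, the only monomials of degree one or two in $x$ that can have nonzero value are the following.

| Monomial | Value divided by $\omega$ |
|---|---|
| $x_b$ | $F(\alpha-b)$ |
| $x_bx_{b'}$, for distinct corners | $F(\alpha-b-b')$ |
| $x_b^2$ | $F(\alpha-b-b^\leftarrow)$ |
| $x_{i-1}x_i$, for $b$ in row $i$ with $\alpha_{i-1}=\alpha_i$ | $F(\alpha-b-b^\uparrow)$ |
| $x_{i-1}^2$, in the same situation | $-F(\alpha-b-b^\uparrow)$ |

Here and below, a term is zero if removing the indicated cells does not leave a shape. By (1), $\langle\xi\rangle_\sigma=\langle\bar\xi\rangle_\sigma$ and
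$$\langle\bar\xi^2\rangle_\sigma-\langle\xi^2\rangle_\sigma=\xi[y_j]^2\sum_{r\le i<i'}\langle x_ix_{i'}\rangle_\sigma\ge0.$$
Put $\xi_b=\bar\xi[x_b]$ and $\xi_p=\xi[y_p]$ for $p<j$. Applying $2st-t^2\le s^2$ to the last two rows of the table gives
$$\begin{aligned}\omega^{-1}\langle\bar\xi^2\rangle_\sigma\le{}&\sum_{b\ne b'}\xi_b\xi_{b'}F(\alpha-b-b')+\sum_b\xi_b^2\big(F(\alpha-b-b^\leftarrow)+F(\alpha-b-b^\uparrow)\big)\\&+2\sum_{b,p}\xi_b\xi_pF(\alpha-b;\beta+e_p)+\sum_{p,p'}\xi_p\xi_{p'}F(\alpha;\beta+e_p+e_{p'}).\end{aligned}\tag{6}$$
Equality holds when rows of equal length have equal coefficients.

Let $j\ge2$. The state $\sigma^\dagger$ has active row $1$, so the set of vectors $z$ in (1) is permutation invariant. By (5), its functional is therefore $x^ay^\gamma\mapsto\omega w_{j-1}(\alpha)G(\alpha-a;\beta+\gamma)$, where $G$ is the alternating extension of $F/w_{j-1}$. So the analogue of (6) for $G$ and $\xi^\dagger$ holds with equality.

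Removing a cell $b$ multiplies $w_{j-1}$ by $u_{j-1}(b)$. This proves the linear identity. It also shows that the two versions of (6) agree term by term, except in the second sum. There, the terms for $\sigma$ equal those for $\sigma^\dagger$ multiplied by $u_{j-1}(b^\leftarrow)/u_{j-1}(b)\le1$ and $u_{j-1}(b^\uparrow)/u_{j-1}(b)\le1$, respectively. This proves (b).

For $j=1$ we have $F=w_0$. Then (c) follows from (6), because $u_0(b^\leftarrow)+u_0(b^\uparrow)\le u_0(b)$. ∎

Call a quadratic form $Q$ *hyperbolic* if it has at most one positive eigenvalue. Equivalently, $Q\le0$ on some hyperplane. We use two standard properties of such forms.

* **(H1)** If $Q(a)>0$, then $Q(a)Q(\zeta)\le Q(a,\zeta)^2$ for all $\zeta$.
* **(H2)** If $Q(a)\ge0$, $Q(a,\cdot)\ne0$ and $Q(a,\zeta)=0$, then $Q(\zeta)\le0$.

To see (H2), suppose $Q(\zeta)>0$. Then $Q\le0$ on $\zeta^\perp$, which forces $a$ into the kernel of $Q$.

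**Lemma 4.** For every state $\sigma$, the form $\xi\mapsto\langle\xi^2\rangle_\sigma$ is hyperbolic.

*Proof.* Induct upward from the leaves. At skip and end states, Lemma 3 bounds the form above by a linear pullback of a hyperbolic form.

At a branch state, suppose $\langle y_j\xi\rangle_\sigma=0$. Since $\langle x_ry_j\rangle_{\sigma''}>0$, equation (3) lets us choose $\tau$ so that $\langle y_j\xi'\rangle_{\sigma'}=\langle y_j\xi''\rangle_{\sigma''}=0$. Both children have $\langle y_j^2\rangle>0$. Hence (H1) and (4) give $\langle\xi^2\rangle_\sigma\le0$. ∎

## 4. The transport theorem

From now on the weights are admissible.

The *initial state* for content $\nu$ is $(m,1,\Lambda,\nu,1)$. Each state below it records the letters already placed, and we keep this record when we alter $\beta$. Completions then become tableaux, with weight $\operatorname{wt}$. The letters of a completion that are not in the record are called *new*.

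A *flow* is a finitely supported real function $M$ on edges such that $\sum_TM(v,T)=0$ for every $v$. Its *demand* at $T$ is $\sum_vM(v,T)$.

**Theorem 5.** Let $\rho$ be a state with a record, with active letter $J$, active row $r$ and remaining content $\beta$. Let
$$\xi_\rho=d\,x_r+\sum_{p\le J}d_py_p\qquad\text{satisfy}\qquad\langle\xi_\rho\rangle_\rho=0.$$
For a completion $T$ of $\rho+e_p$, put $d(T)=d_J+d$ if $p=J$ and $T$ has a new $J$ in row $r$. Otherwise put $d(T)=d_p$.

Then there is a flow $M$ with demands $d(T)\operatorname{wt}(T)$, supported on edges from completions of $\rho$ to completions of the states $\rho+e_p$, such that for each $p\le J$
$$\sum_{(v,T)\text{ with letter }p}\frac{M(v,T)^2}{\operatorname{wt}(T)}\le32N^5\big(A_p^2\langle y_p\rangle_\rho+D_p\big).\tag{7}$$
Here $A_J=|d_J|+|d|$, and $A_p=|d_p|$ for $p<J$. Also $D_p=-\langle\xi_\rho^2\rangle_{\rho-e_p}$ if $\beta_p\ge1$, and $D_p=0$ otherwise.

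It matters that each letter has its own bound, because the numbers $\langle y_p\rangle_\rho$ can differ by exponential factors.

*Proof.* **Step 1: construction.** Attach a linear form $\xi_\sigma$ with $\langle\xi_\sigma\rangle_\sigma=0$ to every state below $\rho$. At skip and end states, use the rules of Lemma 3. At a branch state, pass $\xi'$ and $\xi''$ to the children, choosing $\tau$ so that $\langle\xi'\rangle_{\sigma'}=0$. This is possible by (3), and then (4) gives $\langle\xi''\rangle_{\sigma''}=0$.

Let $v$ be a completion of $\rho$, and follow the path from $\rho$ to its leaf. For $p\le J$, let $\operatorname{out}_p(i)$ be $\bar\xi[x_i]$ at the end state with letter $p$. For $p<J$, let $\operatorname{in}_p(i)$ be $\xi[x_i]$ at the first state with letter $p$. Set $\operatorname{in}_J=0$.

On an edge $(v,T)$ with letter $p\le J$ and row $i$, put
$$M(v,T)=\operatorname{wt}(T)\big(\operatorname{out}_p(i)-\operatorname{in}_p(i)\big).$$
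Put $M=0$ on all other edges.

A branch or skip step changes only the coefficients of the active row and the active letter. Hence $M=0$ when $p=J$ and $i<r$, and $M$ has the stated support.

**Step 2: $M$ is a flow.** Fix $v=(\lambda^l)$ and a slide path $i_0,i_1,\dots$. Let $b_l$ be the corner of $\lambda^l$ in row $i_l$. Put
$$c_l=\operatorname{wt}(v)\,u_0(b_0)\cdots u_{l-1}(b_{l-1})\operatorname{out}_l(i_{l-1})\quad(1\le l\le J),\qquad c_{J+1}=0.$$
For $l<J$, the definition of $\xi^\dagger$ gives $\operatorname{in}_l(i_l)=u_l(b_l)\operatorname{out}_{l+1}(i_l)$. So if step $l\le J$ is level, its edge carries $c_l-c_{l+1}$.

Suppose step $l$ drops from row $i$ to row $i+1$. Then $\lambda^{l-1}_i=\lambda^l_{i+1}$, and row $i+1$ contains the letter $l$. The path to $v$ therefore leaves row $i$ by a skip, which copies the coefficient of $x_{i+1}$ to $x_i$. Hence $\operatorname{out}_l(i)=\operatorname{in}_l(i+1)$. In the exceptional case $l=J$ and $i<r$, both sides are zero. In either case $c_l=c_{l+1}$.

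Thus the edges arising from $i_0$ carry $c_1$ in total. By Lemma 3(c), the sum of $c_1$ over all $i_0$ is $\langle\xi_\sigma\rangle_\sigma=0$, where $\sigma$ is the leaf of $v$.

**Step 3: the demands.** Let $T$ complete $\rho+e_p$, with its new letters $p$ in rows $i_1<\dots<i_s$. Put $v_h=\operatorname{del}(T,p,i_h)$. Let $S_h$ be the sum of the parameters $\tau$ over the first-child steps with letter $p$ and row $i_h$ on the path to $v_s$.

For $h<s$, the path to $v_h$ agrees with the path to $v_s$ until the last of these steps, where it takes the second child. So the coefficient of $x_{i_h}$ changes by $-S_h$ along the path to $v_h$.

Along the path to $v_s$, the coefficient of $x_{i_s}$ changes by $-S_s$, and the coefficient of $y_p$ becomes $d_p+\sum_hS_h$. The end state has active row at most $i_s$. So passing to $\bar\xi$ adds the latter coefficient to that of $x_{i_s}$.

These changes sum to $d_p$. The convention $\operatorname{in}_J=0$ adds $d$ exactly when $p=J$ and $i_1=r$. Hence the demand is $d(T)\operatorname{wt}(T)$.

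Call the edges $(v_h,T)$ with $h<s$ *upper edges*, and let $E$ be their contribution to the left side of (7). The flow on $(v_s,T)$ is the demand minus the flows on the upper edges. By Cauchy–Schwarz, the left side of (7) is at most
$$kA_p^2\langle y_p\rangle_\rho+(k+1)E.\tag{8}$$
If $\beta_p=0$ at $\rho$, there are no upper edges with letter $p$ and we are done. Assume $\beta_p\ge1$.

**Step 4: a potential.** For states with active letter $j\ge p$, put $D(\sigma)=-\langle\xi_\sigma^2\rangle_{\sigma-e_p}$. Then $D(\rho)=D_p$.

We claim that $D(\sigma)\ge0$. If a letter $p$ remains to be placed, this follows from Lemma 4 and (H1), since $\langle y_p\xi_\sigma\rangle_{\sigma-e_p}=0$. Otherwise $j=p$, and (1) together with $\langle\xi_\sigma\rangle_\sigma=0$ gives $D(\sigma)=\xi_\sigma[y_p]^2\langle y_p\rangle_\sigma$.

Apply (4) and Lemma 3 to $\sigma-e_p$. They show that $D(\sigma)$ is at least the sum of $D$ over the children of $\sigma$, as long as their active letter is at least $p$. Therefore
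$$\sum_{\sigma\in\mathcal A}D(\sigma)\le D_p\quad\text{for every antichain $\mathcal A$ of such states.}\tag{9}$$
For $p<J$, keeping the gain in Lemma 3(b) also gives
$$\frac\eta2\sum_\sigma\sum_b\xi_\sigma[x_b]^2\langle x_b^2\rangle_{\sigma-e_p}\le D_p.\tag{10}$$
Here $\sigma$ runs over the first states with letter $p$, and $b$ over the corners of their shapes.

**Step 5: one row.** Let $\sigma=(p,i,\lambda,\beta,\omega)$ be a branch state that is the first on its path with letter $p$ and row $i$. Write $x=x_i$, $y=y_p$ and $a^*=\min(\lambda_i-\lambda_{i+1},\beta_p)$.

Let $\sigma_0=\sigma,\sigma_1,\dots,\sigma_{a^*}$ be the successive first children. Their forms are $\xi_a=\xi_0+t_a(y-x)$ for some numbers $t_a$. Put $V_a=\xi_a[x]=V_0-t_a$. Let $n_a$ be the weight of the completions of $\sigma+e_p$ that put exactly $a$ further letters $p$ in row $i$. We claim that
$$t_1^2n_1+\frac\eta2\sum_{a=2}^{a^*}V_a^2n_a\le D(\sigma).\tag{11}$$

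For $1\le a\le a^*$, put $q_a=\langle\xi_a^2\rangle_{\sigma_{a-1}-e_p}$. At the state $\sigma_{a-1}-e_p$ we have $\langle x\xi_a\rangle=\langle\xi_a\rangle_{\sigma_a}=0$, $\langle x^2\rangle\ge0$ and $\langle xy\rangle>0$. So (H2) gives $q_{a^*}\le0$.

At $\sigma-e_p$ we have $\langle y\xi_0\rangle=\langle x\xi_1\rangle=0$. Hence
$$q_1+D(\sigma)=t_1\langle(y-x)(\xi_0+\xi_1)\rangle=t_1^2\langle(y-x)(y+x)\rangle=t_1^2(n_0+n_1).\tag{12}$$

Now let $2\le a\le a^*$, and let $\zeta$ be the form attached to $\sigma_{a-1}''$. Then $\zeta[x]=V_a$. Let $Q$ be the quadratic form of the state $\sigma_{a-2}''-e_p$. Apply (4) at $\sigma_{a-2}-e_p$ to $\xi_{a-1}$, with $\tau=t_a-t_{a-1}$. This gives
$$q_{a-1}\le q_a+Q(\zeta).\tag{13}$$
By (1) and (5), $Q(x,\zeta)=\langle\zeta\rangle_{\sigma_{a-1}''}=0$ and $Q(x)=n_a>0$.

We now use strict admissibility. The shape $\alpha$ of $\sigma_{a-2}$ satisfies $\alpha_i-\alpha_{i+1}\ge2$. Multiply $u_{p-1}$ at the cell $(i,\alpha_i-1)$ by $1+\eta$, and let $\tilde Q$ be the resulting form. It is hyperbolic by Lemma 4.

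This change multiplies a nonzero term $F_{p-1}(\alpha')$ of (1) by $1+\eta$ exactly when the $i$-th largest of the numbers $\alpha'_h-h$ is at most $\alpha_i-i-2$. Here $z$ is supported on rows below row $i$. So the condition holds for every term of $\langle x^2\rangle$. It fails for every other quadratic monomial, since the first $i$ of these numbers then remain at least $\alpha_i-i-1$. Therefore
$$\tilde Q(\xi)=Q(\xi)+\eta n_a\,\xi[x]^2.$$
Applying (H1) to $\tilde Q$ gives $(1+\eta)n_a\big(Q(\zeta)+\eta n_aV_a^2\big)\le(\eta n_aV_a)^2$. That is,
$$Q(\zeta)\le-\frac{\eta}{1+\eta}n_aV_a^2.$$
Summing (13), and using (12) and $q_{a^*}\le0$, proves (11).

**Step 6: summation.** Group the upper edges in row $i$ by the state $\sigma$ of Step 5 on the path to $v$, and by the number $a$ of new letters $p$ in row $i$ of $T$. Since $T$ also has a new $p$ in a lower row, $1\le a\le a^*$. The tableaux in one group have total weight at most $n_a$.

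If $p<J$, then $M/\operatorname{wt}(T)=V_a-V_0$. Its square is $t_1^2$ for $a=1$, and at most $2V_a^2+2V_0^2$ for $a\ge2$.

To bound the $V_0$ terms, fix a first state $\hat\sigma$ with letter $p$. Every such $\sigma$ below it has $V_0=\xi_{\hat\sigma}[x_i]$, and $i$ is a corner row of the shape of $\hat\sigma$. The sum of $\sum_{a\ge2}n_a$ over these $\sigma$ is at most $\langle x_i^2\rangle_{\hat\sigma-e_p}$, as one sees by removing the last two letters $p$ of row $i$. By (10), the terms $2V_0^2n_a$ sum to at most $4D_p/\eta$ over all rows.

If $p=J$, then $M/\operatorname{wt}(T)=V_a$. We use $V_1^2\le2t_1^2+2V_0^2$, where $V_0=d$ for $\sigma=\rho$ and $V_0=0$ otherwise.

In both cases, apply (11), and then (9) for each of the rows $i<k$. We get
$$E\le\frac{4k}{\eta}D_p+2A_p^2\langle y_p\rangle_\rho.$$
Substituting into (8), with $k\le N$ and $\eta=1/(4N^3)$, proves (7). ∎

## 5. The Markov chain

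Let $\mathcal T=\{\mu-e_s+e_p:s,p\in[m]\}$ and $\Omega=\bigcup_{\nu\in\mathcal T}\Omega(\nu)$. Given positive *multipliers* $\hat Z(\nu)$, let $\pi$ be the probability measure on $\Omega$ proportional to $\operatorname{wt}(T)/\hat Z(\nu)$ on $\Omega(\nu)$. Its conditional law on $\Omega(\nu)$ is $\pi_\nu=\operatorname{wt}/Z(\nu)$. The multipliers are *good* if
$$\pi(\Omega(\nu))\ge\frac1{8N^2}\quad\text{for all }\nu\in\mathcal T.$$

One step from $T$ is as follows.

1. Choose $(s,i)\in[m]\times[k]$ uniformly.
2. If $T$ has content $\mu-e_s+e_p$ for some $p$, and row $i$ contains $p$, let $v=\operatorname{del}(T,p,i)$. Otherwise stay at $T$.
3. Among the at most $km$ edges $(v,T')$, choose one with probability proportional to $\pi(T')$, and move to $T'$.

The transition matrix $P$ is reversible for $\pi$. It is positive semidefinite, being a nonnegative diagonal matrix plus a positive combination of averaging projections. Its Dirichlet form is
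$$\mathcal E(f)=\frac1{km}\sum_{(v,T)}\pi(T)\big(f(T)-f_v\big)^2.$$
Here $v$ runs over the tableaux of the contents $\mu-e_s$, and $f_v$ is the $\pi$-average of $f$ over the neighbours of $v$.

Call $g:\Omega\to[0,1]$ *regular* if it is constant on each $\Omega(\nu)$ with $\nu\ne\mu$. It may be arbitrary on $\Omega(\mu)$.

**Proposition 6.** If the multipliers are good and $g$ is regular, then $\operatorname{Cov}_\pi(g,f)^2\le1536N^{15}\mathcal E(f)$ for every $f$.

*Proof.* Put $\|M\|^2=\sum M(v,T)^2/\pi(T)$. If a flow $M$ has demands $\pi(T)(g(T)-\pi g)$, then
$$\operatorname{Cov}_\pi(g,f)=\sum_{(v,T)}M(v,T)(f(T)-f_v).$$
By Cauchy–Schwarz, it suffices to find such a flow with $\|M\|^2\le1536N^{13}$.

The required demand is a linear combination of the signed measures $\pi_\nu-\pi_\mu$ and $(g-\pi_\mu g)\pi_\mu$. The absolute values of the coefficients sum to at most $1$, so we may treat these measures separately. On $\Omega(\nu)$ we have
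$$1/\pi(T)\le8N^2Z(\nu)/\operatorname{wt}(T).\tag{14}$$
Write $Z_{sp}=Z(\mu-e_s+e_p)$ and $Z=Z(\mu)$.

*The demand $\pi_\nu-\pi_\mu$, where $\nu=\mu-e_s+e_p\ne\mu$.* Apply Theorem 5 to the initial state $\rho$ of content $\mu-e_s$, with $\xi=y_p/Z_{sp}-y_s/Z$. For each letter $l$ we have $Z_{sl}A_l^2\langle y_l\rangle_\rho\le1$.

Suppose $\rho-e_l$ is a state. Let $Q$ be its form, and put $\zeta=y_p/Z_{sp}+y_s/Z$. Then $Q(y_l)=Z_{sl}$, $Q(y_l,\zeta)=2$ and $Q(\xi)+Q(\zeta)\ge0$. By (H1), $D_l\le Q(\zeta)\le4/Z_{sl}$. Now (7) and (14) give
$$\|M\|^2\le8N^2\cdot N\cdot32N^5\cdot5=1280N^8.$$

*The demand $(g-\pi_\mu g)\pi_\mu$.* In the tree of content $\mu$, let $g_\sigma$ be the weighted mean of $g$ over the completions of $\sigma$. For each branch state $\sigma$, with letter $s$ and row $r$, apply Theorem 5 to
$$\rho=\sigma-e_s,\qquad\xi=(g_{\sigma'}-g_{\sigma''})x_r+(g_{\sigma''}-g_\sigma)y_s.$$
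Here $d(T)$ equals $g_{\sigma'}-g_\sigma$ or $g_{\sigma''}-g_\sigma$, according to which child $T$ completes. In particular $\langle\xi\rangle_\rho=\sum_Td(T)\operatorname{wt}(T)=0$. Let $M_\sigma$ be the resulting flow. The demands telescope along each path, so $M=Z^{-1}\sum_\sigma M_\sigma$ has the required demand.

We have $A_s\le2$, and $A_l=0$ for $l\ne s$. Whenever $\rho-e_l$ is a state, it has $\langle x_r^2\rangle\ge0$ and $\langle y_s^2\rangle\ge0$. Hence
$$D_l\le2\langle x_ry_s\rangle_{\rho-e_l}\le2\langle y_s^2\rangle_{\rho-e_l}=2\langle1\rangle_{\sigma+e_s-e_l}.$$
So for each $l\le s$, the right side of (7) is at most $192N^5\langle1\rangle_{\sigma+e_s-e_l}$.

A given tableau extends the records of at most $N^2$ branch states with letter $s$, since the active row and the number of placed letters $s$ then determine the state. We use this once for Cauchy–Schwarz on each edge, and once to get $\sum_\sigma\langle1\rangle_{\sigma+e_s-e_l}\le N^2Z_{ls}$. Flows with different $s$ use different edges. Therefore
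$$\|M\|^2\le8N^2\cdot N^4\cdot192N^5\sum_{l\le s}\frac{Z_{sl}Z_{ls}}{Z^2}.$$
For $l\ne s$, (H1) at the initial state of content $\mu-e_s-e_l$ gives $Z_{sl}Z_{ls}\le Z^2$. Thus $\|M\|^2\le1536N^{13}$. ∎

We do not need a spectral gap. The following consequence is enough.

**Corollary 7.** Run the chain $X_1,\dots,X_L$ with good multipliers and $X_1\sim\pi_\mu$. For regular $g$, the average $\bar g=L^{-1}\sum_hg(X_h)$ satisfies
$$\mathbf E|\bar g-\pi g|\le160N^9/\sqrt L.$$

*Proof.* Expand $g-\pi g=\sum c_i\phi_i$ in an orthonormal eigenbasis of $P$, with eigenvalues $\vartheta_i\in[0,1]$. Proposition 6 shows that $c_i=0$ when $\vartheta_i=1$. Taking $f=\sum c_i\phi_i/(1-\vartheta_i)$ over the remaining indices, it also gives $\sum c_i^2/(1-\vartheta_i)\le1536N^{15}$.

From a stationary start, therefore,
$$\mathbf E(\bar g-\pi g)^2=L^{-2}\sum_ic_i^2\sum_{h,h'}\vartheta_i^{|h-h'|}\le3072N^{15}/L.$$
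Since $\pi_\mu\le8N^2\pi$, starting from $\pi_\mu$ multiplies this bound by at most $8N^2$. ∎

## 6. Proof of Theorem 1

### The weights

For $1\le j<m$ and any cell $b$, let $R_j(b)$ be the minimum of $W(b',j+1)/W(b',j)$ over the cells $b'\in\theta$ weakly southeast of $b$. This set of cells is nonempty. The function $R_j$ weakly increases to the right and downward. Since $W$ is monotone, $R_j(b)=W(b,j+1)/W(b,j)$ on $\theta$. Put
$$u_j(i,c)=R_j(i,c)(1+\eta)^{i+c}.$$

Let $q=1-1/(2N)$. For stages $t=0,\dots,n$, with $n$ chosen below, put
$$u_0^{(t)}(i,c)=4^{i+c}\,q^{(n-t)\mathbf 1[i<k]+t\,\mathbf 1[c\le\kappa_i]}.$$
Every stage is admissible. Write $\operatorname{wt}_t$, $Z_t$ and $\pi_\mu^t$ for the quantities of stage $t$. Each $T\in\Omega$ has $N$ cells, and $q^N\ge1/2$. So
$$1/2\le\operatorname{wt}_{t+1}(T)/\operatorname{wt}_t(T)\le2.\tag{15}$$

Each $\Omega(\nu)$ with $\nu\in\mathcal T$ has at most $N^N$ elements, and they use only columns between $-N$ and $N$. So we can compute an integer $B$, polynomially bounded in the input size, such that all tableau weights lie in $[2^{-B},2^B]$ when the powers of $q$ are omitted. Let $n$ be the least positive integer with
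$$N^N4^Bq^n\le\delta:=\Big(\frac{\varepsilon}{100nN^2}\Big)^2.$$
Both $n$ and $1/\delta$ are polynomially bounded.

At stage $0$, the unique tableau of content $\nu$ lying entirely in row $k$ carries at least a $1-\delta$ fraction of $Z_0(\nu)$. At stage $n$, if $K>0$, the tableaux of shape $\theta$ carry at least a $1-\delta$ fraction of $Z_n(\mu)$.

Define regular functions $\varphi_0,\dots,\varphi_n$ that vanish outside $\Omega(\mu)$. For $t<n$, let $\varphi_t=\operatorname{wt}_{t+1}/(2\operatorname{wt}_t)$ on $\Omega(\mu)$. For $T\in\Omega(\mu)$ of shape $\theta$, let
$$\varphi_n(T)=\prod_{(i,c)\in\theta}(1+\eta)^{-(i+c)(T(i,c)-1)}\in[1/2,1],$$
and let $\varphi_n=0$ elsewhere. Then
$$K=2^n\,Z_0(\mu)\prod_{b\in\theta}\frac{W(b,1)}{u_0^{(n)}(b)}\ \prod_{t=0}^n\pi_\mu^t(\varphi_t).\tag{16}$$
If $K=0$, then $\varphi_n\equiv0$ and the estimate below is exactly $0$. Assume $K>0$. Then $\pi_\mu^t(\varphi_t)\ge1/4$ for all $t$.

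### One run

Choose a polynomially bounded $L$ with $160N^9/\sqrt L\le\delta/(64N^2)$. Consider a run of length $L$ at stage $t$, with good multipliers, started from $\pi_\mu^t$. It serves two purposes.

*Estimation.* The function $\varphi_t$ and the indicators of the sets $\Omega(\nu)$ are regular, with $\pi$-means at least $1/(32N^2)$. Apply Corollary 7 and Markov's inequality. Except with probability $(N^2+1)\sqrt\delta$, all their time averages have relative error at most $\sqrt\delta$.

Dividing $\bar\varphi_t$ by the observed frequency of $\Omega(\mu)$ then estimates $\pi_\mu^t(\varphi_t)$. We also multiply each $\hat Z(\nu)$ by the observed frequency of $\Omega(\nu)$. By (15), the new multipliers give any two sets $\Omega(\nu)$ masses within a factor $8$ at stage $t+1$. So they are good for that stage.

*Resampling.* Select $X_h$ from the run with probability proportional to $\varphi_t(X_h)$, and fail if all these values are zero. For $S\subseteq\Omega(\mu)$, the function $g=\varphi_t\mathbf 1_S$ is regular. Given the run, the selected tableau lies in $S$ with probability $\bar g/\bar\varphi_t\in[0,1]$, where $0/0=0$. We have
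$$\Big|\frac{\bar g}{\bar\varphi_t}-\frac{\pi g}{\pi\varphi_t}\Big|\le\frac{|\bar g-\pi g|+|\bar\varphi_t-\pi\varphi_t|}{\pi\varphi_t}.$$
By Corollary 7, the right side has expectation at most $\delta$, for every $S$.

The selected tableau is therefore within total variation distance $\delta$ of the law proportional to $\varphi_t\pi_\mu^t$. For $t<n$ this law is $\pi_\mu^{t+1}$. For $t=n$ it is the law required in Theorem 1.

### The algorithm

As initial multipliers, take the stage-$0$ weights of the tableaux lying in row $k$. These are good. For $t=0,\dots,n$, do the following with fresh randomness.

1. Start from the tableau of content $\mu$ in row $k$. Resample successively at stages $0,\dots,t-1$, using their stored multipliers.
2. From the resulting tableau, perform an estimation run at stage $t$. Store the estimate of $\pi_\mu^t(\varphi_t)$ and the next multipliers. If some $\Omega(\nu)$ is never visited, stop and output $0$.

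Output the right side of (16), using these estimates and replacing $Z_0(\mu)$ by the weight of the starting tableau. To obtain a sample, resample once more through all the stages $0,\dots,n$, from the starting tableau.

Condition on the success of the earlier estimation runs. The tableau produced in step 1 is then within distance $(t+1)\delta$ of $\pi_\mu^t$. So the probability that some estimation run fails is at most
$$(n+1)\big((n+1)\delta+(N^2+1)\sqrt\delta\big)\le\varepsilon/20.$$
If none fails, the output differs from (16) by $2n+3$ factors, each of which lies in $[1-\sqrt\delta,1+\sqrt\delta]$ or is the reciprocal of such a number. Its relative error is at most $\varepsilon$. The sample has total variation error at most $\varepsilon/20+(n+2)\delta\le\varepsilon$.

The algorithm makes $O(n^2L)$ steps of the chain. Each step involves at most $km$ tableaux and rational numbers of polynomial bit length. The random choices can be simulated by fair coins with exponentially small error. This proves Theorem 1. ∎
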